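\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\ve}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\n}[1]{\Vert #1\Vert}

\begin{document}

\title[Strichartz estimates for rational quadratic forms]
{Sharp Strichartz estimates for rational quadratic forms of arbitrary signature}
\author{Claude}
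\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Strichartz exponent on $\T^d$, for all $d$ and $p$, of the Schr\"odinger flow of every nondegenerate rational quadratic form. It is governed by the Witt index over $\Q$, which can be smaller than the real index appearing in the estimate of Bourgain and Demeter. The proof uses decoupling over an $\ell$-adic field selected by the Hasse--Minkowski theorem. As consequences, we classify the real forms in dimensions $d\ge3$ that obey the elliptic Strichartz estimates, and we decide for which rational forms on $\T^3$ and $\T^4$ the cubic NLS is analytically well-posed for small data in the critical space.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Schr\"odinger flows on flat tori}
Let $\T^d=(\R/\Z)^d$ and $e(x)=e^{2\pi ix}$. A nondegenerate real quadratic form $Q$ on $\R^d$, of signature $(d_+,d_-)$, defines the propagator
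\[
S(t)\phi(x)=\sum_{k\in\Z^d}\widehat\phi(k)\,e\bigl(k\cdot x+tQ(k)\bigr)
\]
and the cubic equation
\begin{equation}\label{equ:NLS}
i\partial_tu+2\pi Q(D)u=\mu|u|^2u,\qquad u(0)=u_0,\qquad \mu\in\{\pm1\},
\end{equation}
where $Q(D)$ has symbol $Q(k)$. The elliptic and hyperbolic Schr\"odinger equations on any flat torus take this form after a linear change of variables. Let $P_{\le N}$ be the projection to frequencies in $[-N,N]^d$. We study the best constant $K_p(Q,N)$ in
\[
\n{S(t)P_{\le N}\phi}_{L^p([0,1]\times\T^d)}\le K_p(Q,N)\n\phi_{L^2(\T^d)},\qquad 2\le p<\infty,\quad N\ge1.
\]

\begin{definition}
The form $Q$ is \emph{rational} if a nonzero real multiple of it has integer coefficients, and \emph{irrational} otherwise.
\end{definition}

Multiplying $Q$ by a nonzero constant changes $K_p$ by a bounded factor. We therefore take rational forms to have integer matrices in the proofs.

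\subsection{Background and motivation}
Throughout the paper,
\[
\alpha=\frac12-\frac1p,\qquad \gamma_p(d,w)=\max\Big\{w\alpha,\ d\alpha-\frac2p\Big\}.
\]
The second entry is the scaling exponent $\frac d2-\frac{d+2}p$.

For definite forms, the problem goes back to Bourgain \cite{B93}. Bourgain and Demeter \cite{BD15} proved that $K_p\lesssim_\ve N^{\gamma_p(d,0)+\ve}$. The factor $N^\ve$ was later removed above the critical exponent on rectangular tori by Killip--Vi\c san \cite{KV} and below it by Wan--Yang \cite{WY}. Herr and Kwak \cite{HK} found the exact logarithm at $p=4$ on the square two-torus.

For indefinite forms, following work of Godet--Tzvetkov \cite{GT} and Wang \cite{W} in two dimensions, Bourgain and Demeter \cite{BD17} proved
\begin{equation}\label{equ:BD}
K_p(Q,N)\lesssim_\ve N^{\gamma_p(d,w_\infty)+\ve},\qquad w_\infty=\min\{d_+,d_-\}.
\end{equation}
Their decoupling theorem gives \eqref{equ:BD} for every nondegenerate real form after diagonalization; see also \cite[Appendix B]{HH}. The exponent is optimal for $\sum_j\pm k_j^2$, because this form vanishes on a sublattice of rank $w_\infty$. We refer to \cite{HH,LZ1,LZ2,BW} for refinements and nonlinear applications, and to \cite{T4} for long-time estimates on $\T^4$.

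An indefinite form may have no such sublattice, and then the question is what should replace \eqref{equ:BD}. The available answers are two-dimensional. Guth, Maldague and Oh \cite{GMO} proved a decoupling theorem into overlapping flat rectangles and applied it to lattices without null lines. Liang, Shen and Wang \cite{LSW} showed that, for $ak_1^2+bk_2^2$ with $a,b$ nonzero integers, $K_4$ is comparable to $(\log N)^{1/4}$ if $-ab$ is not a square and to $N^{1/4}$ if it is. The method of \cite{LSW} counts additive quadruples, while the critical exponent $2(d+2)/d$ is not an even integer for $d\ge3$. The decoupling theorem of \cite{GMO} fails for $d\ge3$, as is shown in that paper. Here we answer the question for rational forms in every dimension.

\subsection{Main results}

\subsubsection{The Witt index}
\begin{definition}
The \emph{Witt index} $w=w(Q)$ of a rational form is the largest dimension of a subspace of $\Q^d$ on which $Q$ vanishes. The form is \emph{anisotropic} if $w=0$.
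\end{definition}

One always has $w\le w_\infty$. The inequality is strict for the indefinite anisotropic forms
\begin{equation}\label{equ:examples}
k_1^2-2k_2^2,\quad k_1^2+k_2^2-3k_3^2,\quad k_1^2+k_2^2+k_3^2-7k_4^2,\quad k_1^2+k_2^2-3k_3^2-3k_4^2.
\end{equation}
It stays strict when hyperbolic planes are added, so examples exist in every dimension $d\ge2$. When $d_+=d_-$, it is strict whenever $(-1)^{d/2}\det Q$ is not a square. By Meyer's theorem, it can be strict only if $|d_+-d_-|\le2$.

\subsubsection{Sharp estimates and nonlinear consequences}
\begin{theorem}[Sharp Strichartz estimates]\label{thm:main}
Let $Q$ be a nondegenerate rational form in $d\ge1$ variables with Witt index $w$. For $2\le p<\infty$ and $\ve>0$,
\begin{equation}\label{equ:main}
N^{\gamma_p(d,w)}\lesssim_{Q,p}K_p(Q,N)\lesssim_{Q,p,\ve}N^{\gamma_p(d,w)+\ve}.
\end{equation}
If $p>p_*:=2+\frac4{d-w}$, then $K_p(Q,N)\sim_{Q,p}N^{\frac d2-\frac{d+2}p}$.
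\end{theorem}

For the last form in \eqref{equ:examples}, for instance, \eqref{equ:BD} gives $K_3\lesssim N^{1/3+\ve}$, whereas Theorem~\ref{thm:main} gives $K_3\lesssim N^\ve$. The theorem also supplies the new implication in the following classification, which concerns all real forms.

\begin{theorem}[Forms with elliptic Strichartz estimates]\label{thm:class}
Let $Q$ be a nondegenerate real form in $d\ge3$ variables. The following are equivalent:
\begin{enumerate}
\item $K_{2(d+2)/d}(Q,N)\lesssim_\ve N^\ve$ for all $\ve>0$;
\item there is $p>2$ such that $K_p(Q,N)\lesssim_\ve N^\ve$ for all $\ve>0$;
\item $Q$ is definite, or $Q$ is rational and anisotropic.
\end{enumerate}
Indefinite forms with these properties exist for $d=3,4$ and for no larger $d$.
\end{theorem}

To exclude irrational forms, we use the effective Oppenheim theorem in the preprint \cite{LMWY} of Lindenstrauss, Mohammadi, Wang and Yang. No other result here depends on it.

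In signatures $(2,1)$ and $(2,2)$, estimate \eqref{equ:BD} reaches the scaling exponent only for $p\ge4$, which leaves no room for the critical theory of \eqref{equ:NLS}. The Witt index decides this case.

\begin{theorem}[Critical well-posedness]\label{thm:NLS}
Let $d\in\{3,4\}$, $s=\frac d2-1$, and let $Q$ be nondegenerate and rational.
\begin{enumerate}
\item If $w<d-2$, then for all sufficiently small $u_0\in H^s(\T^d)$, equation \eqref{equ:NLS} has a solution in $C([0,1];H^s)\cap Y^s$. It is unique in a fixed small ball of that space and depends real-analytically on $u_0$.
\item If $w=d-2$, no map from a neighborhood of $0$ in $H^s$ to $H^s$ that agrees with the time-one flow on smooth solutions is $C^3$ at the origin.
\end{enumerate}
\end{theorem}

The space $Y^s$ is recalled in Subsection~\ref{sub:Y}. Since $w\le d/2$, the two cases are exhaustive.

\subsubsection{Dependence on the torus}
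\begin{corollary}
Let $d\ge2$ and $|d_+-d_-|\le2$, with $w_\infty\ge1$. Among the forms of signature $(d_+,d_-)$, there is a dense set on which \eqref{equ:BD} is sharp for all $p$, and a dense set on which it improves by a power of $N$ for all $2<p<2+\frac4{d-w_\infty}$. In signatures $(2,1)$ and $(2,2)$, each alternative of Theorem~\ref{thm:NLS} occurs on a dense set. The same holds within the class of diagonal forms.
\end{corollary}

\begin{proof}
The form $\sum_j\pm k_j^2$ has $w=w_\infty$. Diagonal forms with $w<w_\infty$ are obtained from \eqref{equ:examples} by adding copies of $k^2-k'^2$ and, if necessary, changing the sign. The Witt index is invariant under $GL_d(\Q)$, which is dense in $GL_d(\R)$. The same is true of the diagonal subgroups.
\end{proof}

\subsubsection{Comparison with real and non-archimedean decoupling}
Real decoupling sees every real null subspace, including those without lattice points, and this is the source of $w_\infty$ in \eqref{equ:BD}. For an integral form, however, one may split the frequencies into residue classes modulo powers of any prime $\ell$. The loss then comes from null subspaces over $\Q_\ell$. We choose the completion of $\Q$ in which these are no larger than the rational ones.

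The use of $\ell$-adic decoupling for periodic exponential sums is due to Guo, Li and Yung \cite{GLY}; see also \cite{Li,J}. In \cite{JL,J}, isotropy over $\Q_\ell$ is identified as an obstruction to elliptic behavior. Our Theorem~\ref{thm:dec} is the $\ell$-adic counterpart of the theorem of \cite{BD17}, and its proof follows the scheme of \cite{BG,BD15,BD17}; compare \cite{GOZZ} for degenerate forms. We give it in full.

\begin{remark}
Two questions are not settled here. We do not determine the exponent of an irrational form, beyond Theorem~\ref{thm:class}, and we do not remove $N^\ve$ from \eqref{equ:main} for $p\le p_*$.
\end{remark}

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects notation and the local--global lemma. Section~\ref{sec:str} proves the decoupling theorem and Theorems~\ref{thm:main} and~\ref{thm:class}. Section~\ref{sec:NLS} proves Theorem~\ref{thm:NLS}. The multilinear estimate needed in Section~\ref{sec:str} is proved in Appendix~\ref{app}.

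\section{Preliminaries}\label{sec:prelim}

\subsection{Fourier analysis over $\Q_\ell$}
Fix a prime $\ell$. Let $\chi$ be the additive character of $\Q_\ell$ with kernel $\Z_\ell$ such that $\chi(a\ell^{-j})=e(a\ell^{-j})$ for $a\in\Z$. We write $f(y)=\int\widehat f(\zeta)\chi(\zeta\cdot y)\,d\zeta$ and work with locally constant, compactly supported functions. A \emph{ball of radius $\ell^b$} in $\Q_\ell^n$ is a coset of $\ell^{-b}\Z_\ell^n$. The notation $L^r_\#(B)$ refers to normalized measure on $B$.

Let $\Gamma$ be a compact open subgroup and $\Gamma^*$ its annihilator. The Fourier transform of $\mathbf 1_\Gamma$ is a multiple of $\mathbf 1_{\Gamma^*}$. This has the following consequences, which can also be applied in a subset of the variables.
\begin{enumerate}
\item[(F1)] If $\widehat f$ is supported in a coset of $\Gamma$, then $|f|$ is constant on cosets of $\Gamma^*$.
\item[(F2)] The Fourier projection to a coset of $\Gamma$ is a contraction on $L^r(B)$, $1\le r\le\infty$, whenever $B$ is a union of cosets of $\Gamma^*$.
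\item[(F3)] Multiplication by the indicator of a coset of $\Gamma^*$ enlarges Fourier supports by at most $\Gamma$. Functions with Fourier supports in distinct cosets of $\Gamma$ are orthogonal on each coset of $\Gamma^*$.
\end{enumerate}
If $g_1,\dots,g_M$ have Fourier supports in distinct cosets of $\Gamma$, then interpolation between $L^2$ and $L^\infty$, using (F2), gives
\begin{equation}\label{equ:flat}
\Big\Vert\sum_ig_i\Big\Vert_p\le M^\alpha\Big(\sum_i\n{g_i}_p^2\Big)^{1/2}.
\end{equation}

\subsection{The spaces $Y^s$}\label{sub:Y}
Following Herr, Tataru and Tzvetkov \cite[Section 2]{HTT}, set
\[
\n u_{Y^s}^2=\sum_{k\in\Z^d}\langle k\rangle^{2s}\n{e(-tQ(k))\widehat u(t,k)}_{V^2_t}^2,
\]
where $V^2$ is the space of functions of bounded quadratic variation. We restrict to $0\le t\le1$. The squared norm is additive over disjoint frequency sets. We need the following facts from \cite{HTT}, whose proofs do not depend on the symbol.
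\begin{enumerate}
\item[(Y1)] $\n u_{L^\infty H^s}\lesssim\n u_{Y^s}$ and $\n{S(t)\phi}_{Y^s}\lesssim\n\phi_{H^s}$.
\item[(Y2)] For $F\in L^1H^s$, $\n{\int_0^tS(t-t')F(t')\,dt'}_{Y^s}\lesssim\sup_{\n v_{Y^{-s}}\le1}|\iint F\overline v\,dx\,dt|$.
\item[(Y3)] If $p>2$ and $\n{S(t)P_C\phi}_{L^p}\le M\n\phi_{L^2}$ for a frequency set $C$ and all $\phi$, then $\n{P_Cu}_{L^p}\lesssim_pM\n{P_Cu}_{Y^0}$.
\end{enumerate}

\subsection{Null subspaces}
For a possibly degenerate form $Q$ over $\Q_\ell$, let $w_\ell(Q)$ be the largest dimension of a subspace of $\Q_\ell^d$ on which $Q$ vanishes.

\begin{lemma}[Choice of the completion]\label{lem:hasse}
If $Q$ is a nondegenerate integral form, then either $w=w_\infty$, or $w=w_\ell(Q)$ for some prime $\ell$.
\end{lemma}

\begin{proof}
Over $\Q$, write $Q$ as the orthogonal sum of $w$ hyperbolic planes and an anisotropic form $Q_0$. By the Hasse--Minkowski theorem \cite[Chapter IV]{S}, $Q_0$ remains anisotropic over $\R$ or over some $\Q_\ell$. Over that field, the same splitting is a Witt decomposition. By Witt's theorem, the maximal null subspaces there have dimension $w$.
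\end{proof}

\section{Sharp Strichartz estimates}\label{sec:str}

\subsection{Decoupling input for the Strichartz estimates}
In this subsection, $p$ and $\ell$ are fixed and $Q$ is a form with coefficients in $\Z_\ell$, possibly degenerate. We write
\[
Q(\xi+\zeta)=Q(\xi)+A\xi\cdot\zeta+Q(\zeta),
\]
with $A$ a symmetric matrix over $\Z_\ell$, and put $n=d+1$. Let $\cP_m$ be the set of cosets of $\ell^m\Z_\ell^d$ in $\Z_\ell^d$, called \emph{caps}, and let
\[
\cN_m(Q)=\{(\xi,\omega)\in\Z_\ell^d\times\Z_\ell:\ \omega\equiv Q(\xi)\bmod\ell^{2m}\}.
\]
For a compact open set $\tau\subset\Z_\ell^d$, define $f_\tau$ by restricting $\widehat f$ to $\tau\times\Q_\ell$. Let $D_Q(m)$ be the least constant such that
\[
\n f_p\le D_Q(m)\,\cR,\qquad \cR:=\Big(\sum_{\theta\in\cP_m}\n{f_\theta}_p^2\Big)^{1/2},
\]
whenever $\widehat f$ is supported in $\cN_m(Q)$. Clearly $1\le D_Q(m)\le\ell^{md/2}$, and $D_Q$ is unchanged by substitutions in $GL_d(\Z_\ell)$.

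\begin{theorem}[$\ell$-adic decoupling]\label{thm:dec}
For every such $Q$ and every $\ve>0$,
\[
D_Q(m)\lesssim_{Q,p,\ell,\ve}\ell^{(\gamma_p(d,w_\ell(Q))+\ve)m}.
\]
\end{theorem}

\subsubsection{Rescaling and degenerate forms}
\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}
\item If $\widehat f$ is supported in $\cN_m(Q)$ and $0\le j\le m$, then
\begin{equation}\label{equ:rescale}
\Big(\sum_{\tau\in\cP_j}\n{f_\tau}_p^2\Big)^{1/2}\le D_Q(m-j)\,\cR.
\end{equation}
Consequently $D_Q(m)\le D_Q(j)D_Q(m-j)$, and $\eta(Q)=\lim_mm^{-1}\log_\ell D_Q(m)$ exists.
\item If $\eta\le\gamma$ on a compact set of forms, then $D_Q(m)\le C_\ve\ell^{(\gamma+\ve)m}$ uniformly on that set.
\item Write $\xi=(\xi',\xi'')$. If $(\xi',\omega)\in\cN_m(Q')$ on the support of $\widehat f$, then $f$ decouples into caps of level $m$ in $\xi'$ with constant $D_{Q'}(m)$.
\end{enumerate}
\end{lemma}

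\begin{proof}
For $\xi_\tau\in\tau$, the affine map
\[
(\xi,\omega)\mapsto\Big(\ell^{-j}(\xi-\xi_\tau),\ \ell^{-2j}\big(\omega-Q(\xi_\tau)-A\xi_\tau\cdot(\xi-\xi_\tau)\big)\Big)
\]
sends the part of $\cN_m(Q)$ over $\tau$ onto $\cN_{m-j}(Q)$ and sends caps to caps. This proves \eqref{equ:rescale}. The rest of (1) follows from $\cN_m\subset\cN_j$ and Fekete's lemma.

For (2), given $Q$, choose $j\ge1$ with $D_Q(j)\le\ell^{(\gamma+\ve)j}$. If $\widetilde Q\equiv Q\bmod\ell^{2j}$, then $\cN_j(\widetilde Q)=\cN_j(Q)$. By (1), $D_{\widetilde Q}(m)\le\ell^{jd/2}\ell^{(\gamma+\ve)m}$ for all $m$. Finitely many such neighborhoods cover the compact set.

For (3), fix the variables dual to $\xi''$, apply the definition of $D_{Q'}(m)$, and integrate using Minkowski's inequality.
\end{proof}

We prove $\eta(Q)\le\gamma:=\gamma_p(d,w_\ell(Q))$ by induction on $d$. The case $d=0$ is trivial.

Suppose first that $Q$ has a radical of dimension $r\ge1$. After a substitution in $GL_d(\Z_\ell)$, we have $Q(\xi',\xi'')=Q'(\xi')$ with $\xi''\in\Z_\ell^r$, and $w_\ell(Q')=w_\ell(Q)-r$. Lemma~\ref{lem:basic}(3), followed by \eqref{equ:flat} in $\xi''$, gives
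\[
\eta(Q)\le\gamma_p\big(d-r,w_\ell(Q)-r\big)+r\alpha=\gamma.
\]
We may therefore assume that $\det A\ne0$.

\subsubsection{The broad--narrow decomposition}
Let $j\ge1$. Call caps $\tau_0,\dots,\tau_d\in\cP_{2j}$ \emph{transverse} if there are $\xi_i\in\tau_i$ such that
\begin{equation}\label{equ:transverse}
\Z_\ell(\xi_1-\xi_0)+\dots+\Z_\ell(\xi_d-\xi_0)\supset\ell^{2j-1}\Z_\ell^d.
\end{equation}

\begin{lemma}\label{lem:BG}
If $m\ge2j$ and $\widehat f$ is supported in $\cN_m(Q)$, then
\[
\n f_p\le C_\ve\ell^{(\gamma+\ve)j}\Big(\sum_{\sigma\in\cP_j}\n{f_\sigma}_p^2\Big)^{1/2}
+\ell^{4jd}\sum_{\tau_0,\dots,\tau_d\ \mathrm{transverse}}\Big\Vert\prod_{i=0}^d|f_{\tau_i}|^{1/n}\Big\Vert_p,
\]
where $C_\ve$ is independent of $j$ and $m$.
\end{lemma}

\begin{proof}
Fix a ball $B$ of radius $\ell^{2j}$. By (F1), $|f_\tau|$ is constant on $B$ for each $\tau\in\cP_{2j}$. Let $c_B$ be the largest of these constants, and call $\tau$ \emph{significant} if $|f_\tau|\ge\ell^{-2jd}c_B$ on $B$. Choose a point $\xi_\tau$ in each significant cap, and let $\xi_0$ be one of these points. Let $\cM$ be the $\Z_\ell$-module generated by the differences $\xi_\tau-\xi_0$.

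\emph{Case 1: $\cM\supset\ell^{2j-1}\Z_\ell^d$.} By Nakayama's lemma, $d$ of the generators form a basis of $\cM$. Hence some significant caps $\tau_0,\dots,\tau_d$ are transverse, and on $B$,
\[
|f|\le\ell^{2jd}c_B\le\ell^{4jd}\prod_i|f_{\tau_i}|^{1/n}.
\]

\emph{Case 2: $\cM\not\supset\ell^{2j-1}\Z_\ell^d$.} By the theory of elementary divisors, there is $U\in GL_d(\Z_\ell)$ such that every significant cap lies in
\[
\Sigma=\xi_0+U\big(\Z_\ell^{d-1}\times\ell^{2j}\Z_\ell\big).
\]
Thus $|f-f_\Sigma|\le c_B$ on $B$. By (F3), the Fourier support of $\mathbf 1_Bf_\Sigma$ consists of points $(\xi,\omega)$ with $\xi\in\Sigma$ and $\omega\equiv Q(\xi)\bmod\ell^{2j}$. Writing $\xi=\xi_0+U(\xi',\xi'')$, we have at these points
\[
\omega-Q(\xi_0)-A\xi_0\cdot(\xi-\xi_0)\equiv Q_U(\xi')\bmod\ell^{2j},\qquad Q_U(\xi'):=Q\big(U(\xi',0)\big).
\]
After this affine change of variables, Lemma~\ref{lem:basic}(3) applies at level $j$. The resulting pieces are $\mathbf 1_Bf_{\Sigma\cap\sigma}$, $\sigma\in\cP_j$. By (F2),
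\[
\n{f_{\Sigma\cap\sigma}}_{L^p(B)}\le\n{f_\sigma}_{L^p(B)},\qquad
c_B|B|^{1/p}\le\max_{\sigma\in\cP_j}\n{f_\sigma}_{L^p(B)}.
\]
Therefore
\[
\n f_{L^p(B)}\le\big(1+D_{Q_U}(j)\big)\Big(\sum_{\sigma\in\cP_j}\n{f_\sigma}_{L^p(B)}^2\Big)^{1/2}.
\]
The forms $Q_U$ have $d-1$ variables, range over a compact set, and satisfy $w_\ell(Q_U)\le w_\ell(Q)$. The induction hypothesis and Lemma~\ref{lem:basic}(2) give $1+D_{Q_U}(j)\le C_\ve\ell^{(\gamma+\ve)j}$.

To finish, take the $\ell^p$-norm over the balls $B$ and apply Minkowski's inequality.
\end{proof}

\subsubsection{Conclusion of the induction}
The next proposition uses only that $Q$ is nondegenerate. It is proved in Appendix~\ref{app}.

\begin{proposition}[Multilinear gain]\label{prop:multi}
Suppose that $\det A\ne0$ and $\eta(Q)>\max\{0,d\alpha-2/p\}$. There is $\eta'<\eta(Q)$, independent of $j$, such that
\[
\Big\Vert\prod_{i=0}^d|f_{\tau_i}|^{1/n}\Big\Vert_p\le C_j\,\ell^{\eta'm}\,\cR
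\]
for all transverse $\tau_0,\dots,\tau_d\in\cP_{2j}$, all $m\ge2j$, and all $f$ with Fourier support in $\cN_m(Q)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
Suppose that $\eta(Q)>\gamma$. Lemma~\ref{lem:BG}, \eqref{equ:rescale} and Proposition~\ref{prop:multi} give
\[
D_Q(m)\le C_\ve\ell^{(\gamma+\ve)j}D_Q(m-j)+C_j\ell^{\eta'm},\qquad m\ge2j.
\]
Choose $\eta''$ with $\max\{\gamma,\eta'\}<\eta''<\eta(Q)$. Then choose $\ve<\eta''-\gamma$, and $j$ so large that $C_\ve\ell^{(\gamma+\ve-\eta'')j}\le\frac12$. The sequence $a_m=\ell^{-\eta''m}D_Q(m)$ satisfies $a_m\le\frac12a_{m-j}+C_j$, so it is bounded. This contradicts $\eta''<\eta(Q)$.
\end{proof}

\subsection{The Strichartz estimates}
\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
If $w=w_\infty$, the upper bound in \eqref{equ:main} is \eqref{equ:BD}. Otherwise, Lemma~\ref{lem:hasse} provides a prime $\ell$ with $w_\ell(Q)=w$. Put $\kappa(k)=(k,Q(k))\in\Z^{d+1}$ and
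\[
u(z)=\sum_{k\in[-N,N]^d}a_k\,e(\kappa(k)\cdot z),\qquad z=(x,t)\in\T^{d+1},\qquad\n a_{\ell^2}=1.
\]
Let $m$ be the least integer with $\ell^m>2N$, and let $B=\ell^{-2m}\Z_\ell^{d+1}$. For fixed $z$, define
\[
f(y)=\mathbf 1_B(y)\sum_ka_k\,e(\kappa(k)\cdot z)\,\chi(\kappa(k)\cdot y).
\]
The Fourier support of $f$ lies in $\cN_m(Q)$, and each cap in $\cP_m$ contains at most one $k$. Hence $\cR=|B|^{1/p}$. Moreover, $f$ is constant on cosets of $\Z_\ell^{d+1}$. The quotient $B/\Z_\ell^{d+1}$ is identified with the finite subgroup $H=\ell^{-2m}\Z^{d+1}/\Z^{d+1}$ of $\T^{d+1}$, and on it $f(y)=u(z+y)$. Therefore
\[
\frac1{\#H}\sum_{y\in H}|u(z+y)|^p\le D_Q(m)^p.
\]
Integrating in $z$ gives $K_p(Q,N)\le D_Q(m)$. Since $\ell^m\le2\ell N$, Theorem~\ref{thm:dec} proves the upper bound in \eqref{equ:main}.

Now let $p>p_*$. We use the truncated restriction estimate of Henriot and Hughes \cite{HH}, which extends an argument of \cite{B93}. It states that for a nondegenerate form with integer matrix there is $C>0$ such that
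\begin{equation}\label{equ:HH}
\int_{|u|\ge CN^{d/4}}|u|^p\lesssim_{Q,p}N^{\frac{dp}2-(d+2)}\qquad\text{for }p>\frac{2(d+2)}d.
\end{equation}
This applies because $p_*\ge2(d+2)/d$. On the complementary set, \eqref{equ:main} at $p_*$ gives
\[
\int_{|u|<CN^{d/4}}|u|^p\lesssim_\ve N^{\frac d4(p-p_*)+\frac{dp_*}2-(d+2)+\ve}=N^{\frac{dp}2-(d+2)-\frac d4(p-p_*)+\ve}.
\]
Taking $\ve$ small completes the proof.
\end{proof}

\subsection{Sharpness of the estimates}
\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
If $\widehat\phi$ is the indicator of $[-N,N]^d\cap\Z^d$, then $|S(t)\phi|\gtrsim N^d$ for $|x|\le c/N$ and $0\le t\le c/N^2$. This gives $K_p\gtrsim N^{d\alpha-2/p}$.

Next let $v_1,\dots,v_w\in\Z^d$ span a null subspace, and take
\[
\phi(x)=\prod_{i=1}^w\ \sum_{0\le a\le cN}e(av_i\cdot x).
\]
Then $S(t)\phi=\phi$. The map $x\mapsto(v_i\cdot x)_i$ carries Haar measure on $\T^d$ to Haar measure on $\T^w$, so $\n\phi_{L^p}/\n\phi_{L^2}\gtrsim N^{w\alpha}$.
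\end{proof}

\subsection{Irrational forms}
We use the following part of the main theorem of \cite{LMWY}. There are absolute constants $C_0\ge1$ and $c_0>0$ with this property. Let $q$ be an indefinite ternary form of determinant $1$, let $R$ be large in terms of $q$, and let $T\ge R^{C_0}$. Then at least one of the following holds:
\begin{enumerate}
\item[(a)] $|q(v)|\le R^{-c_0}$ for some $v\in\Z^3$ with $0<|v|\le T$;
\item[(b)] $\n{q-(\det q')^{-1/3}q'}\le R^{C_0}(\log T)^{C_0}/T$ for some integer matrix $q'$ with $0<|\det q'|\le R$.
\end{enumerate}

\begin{lemma}\label{lem:opp}
Let $Q$ be nondegenerate, indefinite and irrational, with $d\ge3$. There is $c>0$ such that, for arbitrarily large $T$, some $k\in\Z^d$ satisfies $0<|k|\lesssim T$ and $|Q(k)|\lesssim T^{-c}$.
\end{lemma}

\begin{proof}
The triples of vectors spanning a three-dimensional space on which $Q$ is nondegenerate and indefinite form a nonempty open set. Choose a rational triple $(u_1,u_2,u_3)$ in it with $Q(u_1)\ne0$. If every nearby rational triple $(u_1,u_2,u)$ gave a rational restriction, then $Q(u)/Q(u_1)$ would be rational at all rational points of an open set. Taking second differences would show that $Q$ is rational. Hence, after clearing denominators and normalizing, a multiple of $Q$ restricts on a sublattice to an irrational indefinite ternary form $q$ of determinant $1$.

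Let $\vartheta$ be an irrational ratio of two entries of $q$, and take $R=T^{1/(4C_0)}$. Suppose that (b) holds for all large dyadic $T$. The error in (b) is then at most $T^{-1/2}$, and the entries of $q'$ are $O(T^{1/12})$. We obtain fractions with
\[
|\vartheta-a_T/b_T|\lesssim T^{-1/2},\qquad 0<|b_T|\lesssim T^{1/12}.
\]
For large $T$, these bounds force $a_T/b_T=a_{2T}/b_{2T}$. Thus $\vartheta$ is rational, a contradiction. So (a) holds for arbitrarily large $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
The implication (3)$\Rightarrow$(1) follows from \cite{BD15} and Theorem~\ref{thm:main}, and (1)$\Rightarrow$(2) is immediate.

Suppose that (3) fails. If $Q$ is rational, then $w\ge1$ and \eqref{equ:main} rules out (2). Otherwise, take $k$ and $T$ from Lemma~\ref{lem:opp}. Choose an integer $L\sim T^{c/2}$ with $L^2|Q(k)|\le\frac1{20}$, and set $\phi=\sum_{a=1}^Le(ak\cdot x)$. We have $|S(t)\phi(x)|\ge L/2$ whenever $0\le t\le1$ and $k\cdot x$ is within $\frac1{20L}$ of an integer. Hence $K_p(Q,CLT)\gtrsim L^\alpha$, and again (2) fails.

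The last assertion follows from \eqref{equ:examples} and Meyer's theorem \cite[Chapter IV]{S}, which says that an indefinite rational form in at least five variables is isotropic.
\end{proof}

\section{Critical well-posedness for the cubic NLS}\label{sec:NLS}

\begin{proof}[Proof of Theorem~\ref{thm:NLS}(1)]
We follow \cite{HTT,KV}. The hypothesis gives $d-w\ge3$, so $p_*\le10/3$. Let $C$ be a frequency cube of side $M$. Theorem~\ref{thm:main}, Galilean invariance and (Y3) give
\begin{equation}\label{equ:cube}
\n{P_Cu}_{L^p}\lesssim M^{\frac d2-\frac{d+2}p}\n{P_Cu}_{Y^0},\qquad p\in\{7/2,\,7\}.
\end{equation}
We claim that
\begin{equation}\label{equ:quad}
\Big|\iint u_1\overline{u_2}u_3\overline{u_4}\,dx\,dt\Big|\lesssim\n{u_1}_{Y^s}\n{u_2}_{Y^s}\n{u_3}_{Y^s}\n{u_4}_{Y^{-s}}.
\end{equation}
Decompose each factor dyadically, and order the four frequencies as $M_1\ge M_2\ge M_3\ge M_4$. The integral vanishes unless $M_1\sim M_2$. Split the two highest factors into cubes of side $M_3$. Each cube of one interacts with $O(1)$ cubes of the other. Apply H\"older's inequality with exponents $\frac72,\frac72,\frac72,7$, then \eqref{equ:cube}, then Cauchy--Schwarz over the cubes. The integral is bounded by the product of the four $Y^0$-norms times
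\[
(M_3M_4)^s(M_4/M_3)^\delta,\qquad\delta=1-\frac{d+2}7>0.
\]
The frequency of $u_4$ is $O(M_2)$. Passing to the norms in \eqref{equ:quad} therefore leaves the factor $O((M_4/M_3)^\delta)$. Cauchy--Schwarz over $M_1\sim M_2$ and Schur's test over $M_3\ge M_4$ prove \eqref{equ:quad}.

Apply (Y2) to $P_{\le N}(u_1\overline{u_2}u_3)$ and let $N\to\infty$. By \eqref{equ:quad}, the Duhamel term is a bounded real-trilinear map on $C([0,1];H^s)\cap Y^s$. With (Y1), the contraction principle and the analytic implicit function theorem give the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:NLS}(2)]
Here $s=w/2$. Let $v_1,\dots,v_w\in\Z^d$ span a null subspace, and consider $u_0(x)=g(v_1\cdot x,\dots,v_w\cdot x)$ with $g$ smooth on $\T^w$. The operator $Q(D)$ annihilates all functions of this form. Hence the solution with data $\ve u_0$ is
\[
u(t)=\ve u_0\exp\big(-i\mu t\ve^2|u_0|^2\big).
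\]
Its third derivative in $\ve$, at $\ve=0$ and $t=1$, is $-6i\mu|u_0|^2u_0$. A $C^3$ flow map would thus imply
\begin{equation}\label{equ:algebra}
\n{|g|^2g}_{H^{w/2}(\T^w)}\lesssim\n g_{H^{w/2}(\T^w)}^3.
\end{equation}
Take $\widehat g(a)=J^{-1/2}\langle a\rangle^{-w}\mathbf 1_{|a|\le2^J}$, so that $\n g_{H^{w/2}}\sim1$. For $2^{J/2}\le|a|\le2^{J-1}$, positivity gives
\[
\widehat{|g|^2g}(a)\ge\sum_{|a_1|,|a_2|\le|a|/4}\widehat g(a_1)\widehat g(a_2)\widehat g(a-a_1+a_2)\gtrsim J\,\widehat g(a).
\]
The left side of \eqref{equ:algebra} is therefore $\gtrsim J$, a contradiction for large $J$.
\end{proof}

\appendix

\section{The multilinear estimate}\label{app}
We prove Proposition~\ref{prop:multi}. Fix transverse caps $\tau_i\in\cP_{2j}$, points $\xi_i$ as in \eqref{equ:transverse}, and $f$ with Fourier support in $\cN_m(Q)$. Constants may depend on $Q,p,\ell,j$, but not on $m$ or $f$. For $2j\le b\le m$, set
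\[
G_b=\prod_{i=0}^d\Big(\sum_{J\in\cP_b,\ J\subset\tau_i}|f_J|^2\Big)^{\frac1{2n}}.
\]
We must estimate $\n{G_{2j}}_p$. By (F1), $G_b$ is constant on each ball $B$ of radius $\ell^b$; we denote the value by $G_b(B)$. Cauchy--Schwarz, Minkowski's inequality and \eqref{equ:rescale} give
\begin{equation}\label{equ:trivial}
G_b\le\ell^{(b'-b)d/2}G_{b'}\quad(b\le b'\le m),\qquad\n{G_b}_p\le D_Q(m-b)\,\cR.
\end{equation}

\subsection{Ball inflation}
The proof of the next lemma contains an ultrametric version of Guth's proof \cite{G} of the multilinear Kakeya inequality of Bennett, Carbery and Tao \cite{BCT}.

\begin{lemma}\label{lem:inflate}
Let $r\ge2$ and $2j\le b\le m$, and let $B$ be a ball of radius $\ell^{2b}$. Then
\[
\n{G_b}_{L_\#^{rn/d}(B)}\lesssim\prod_{i=0}^d\Big(\sum_{J\in\cP_b,\ J\subset\tau_i}\n{f_J}_{L^r_\#(B)}^2\Big)^{\frac1{2n}}.
\]
\end{lemma}

\begin{proof}
Put $v(\xi)=(-A\xi,1)$ and $v_i=v(\xi_i)$. Let $\Lambda$ be the $\Z_\ell$-span of $v_0,\dots,v_d$. By \eqref{equ:transverse},
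\[
\Lambda\supset\ell^{2j-1}A\Z_\ell^d\times\{0\}.
\]
Since $\det A\ne0$, the module $\Lambda$ has basis $v_0,\dots,v_d$ and has bounded index in $\Z_\ell^n$. Moreover,
\begin{equation}\label{equ:directions}
v(\xi)-v_i\in\ell\Lambda\qquad\text{for all }\xi\in\tau_i.
\end{equation}
For $\xi_J\in J$, the support of $\widehat{f_J}$ lies in a coset of
\[
\{(\zeta,\omega):\ \zeta\in\ell^b\Z_\ell^d,\ \ \omega-A\xi_J\cdot\zeta\in\ell^{2b}\Z_\ell\}.
\]
By (F1), $|f_J|$ is invariant under translations by $\ell^{-b}\Lambda$ and by $\ell^{-2b}\Z_\ell\,v(\xi_J)$.

Let $c_J=\n{f_J}_{L^r_\#(B)}$, and omit the caps with $c_J=0$. Define
\[
g_i=\sum_{J\subset\tau_i}c_J^{2-r}|f_J|^r,\qquad s_i=\sum_{J\subset\tau_i}c_J^2.
\]
The mean of $g_i$ on $B$ is $s_i$. H\"older's inequality gives $\sum_{J\subset\tau_i}|f_J|^2\le s_i^{1-2/r}g_i^{2/r}$. It therefore suffices to show that
\begin{equation}\label{equ:kakeya}
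\frac1{|B|}\int_B\prod_ig_i^{1/d}\lesssim\prod_is_i^{1/d}.
\end{equation}

Let $\E_a$ denote averaging over cosets of $\ell^{-a}\Lambda$, so that $\E_bg_i=g_i$. For $b\le a<2b$, the invariance of $|f_J|$ and \eqref{equ:directions} show that $\E_ag_i$ is invariant under $\ell^{-a-1}\Z_\ell v_i$. Identify $\ell^{-a-1}\Lambda/\ell^{-a}\Lambda$ with $\mathbb F_\ell^n$ by means of the basis $v_0,\dots,v_d$. On each coset of $\ell^{-a-1}\Lambda$, the function $\E_ag_i$ is then independent of the $i$th coordinate. The Loomis--Whitney inequality gives
\[
\E_{a+1}\prod_i(\E_ag_i)^{1/d}\le\prod_i(\E_{a+1}g_i)^{1/d}.
\]
Iterating, we get $\E_{2b}\prod_ig_i^{1/d}\le\prod_i(\E_{2b}g_i)^{1/d}$. Finally, $\E_{2b}g_i\le[\Z_\ell^n:\Lambda]\,s_i$ on $B$. This proves \eqref{equ:kakeya}.
\end{proof}

Suppose that $2b\le m$ and $B$ has radius $\ell^{2b}$. By (F3) and (F1),
\begin{equation}\label{equ:orth}
\prod_{i=0}^d\Big(\sum_{J\in\cP_b,\ J\subset\tau_i}\n{f_J}_{L^2_\#(B)}^2\Big)^{\frac1{2n}}=G_{2b}(B).
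\end{equation}
Let $p_0=2n/d$.

\begin{lemma}\label{lem:start}
For $2j\le b\le m$ and $\ve>0$,
\[
\n{G_{2j}}_p\lesssim_\ve\ell^{(\max\{0,\,d\alpha-1/p\}+\ve)b}\,\n{G_b}_p.
\]
\end{lemma}

\begin{proof}
Fix $h$ with $d2^{-h}\le\ve$, and put $b_0=\lfloor2^{-h}b\rfloor$. If $b_0<2j$, then $b$ is bounded and \eqref{equ:trivial} suffices.

Otherwise, let $B$ have radius $\ell^b$. Lemma~\ref{lem:inflate} with $r=2$ and \eqref{equ:orth}, applied on the subballs of $B$, give
\[
\n{G_a}_{L^{p_0}_\#(B)}\lesssim\n{G_{2a}}_{L^{p_0}_\#(B)}\qquad\text{for }2j\le a\le b/2.
\]
We use this $h$ times, starting from $a=b_0$, and use \eqref{equ:trivial} at both ends. Since $b-2^hb_0<2^h$, we obtain
\[
\n{G_{2j}}_{L^{p_0}_\#(B)}\lesssim_\ve\ell^{\ve b}G_b(B).
\]
For $p\le p_0$, the same bound holds in $L^p_\#(B)$. For $p>p_0$, combine it with $G_{2j}\le\ell^{bd/2}G_b(B)$ and note that $\frac d2(1-p_0/p)=d\alpha-1/p$. Summing $p$th powers over $B$ proves the lemma.
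\end{proof}

\subsection{The iteration}
\begin{proof}[Proof of Proposition~\ref{prop:multi}]
Write $\eta=\eta(Q)>0$. If $p\le p_0$, then $d\alpha-1/p\le0$. Lemma~\ref{lem:start} with $b=m$ and \eqref{equ:trivial} give the result with $\eta'=\eta/2$.

Assume that $p>p_0$, and set $r=pd/n\in(2,p)$. Define $\lambda\in(0,1)$ by $\frac1r=\frac\lambda2+\frac{1-\lambda}p$. Then $\lambda=(pd\alpha)^{-1}$, so that
\begin{equation}\label{equ:lambda}
d\alpha-\frac1p=d\alpha(1-\lambda),\qquad d\alpha-\frac2p=d\alpha(1-2\lambda).
\end{equation}
Let $2j\le b\le m/2$, and let $B$ have radius $\ell^{2b}$. Lemma~\ref{lem:inflate}, H\"older's inequality and \eqref{equ:orth} give
\[
\n{G_b}_{L^p_\#(B)}\lesssim G_{2b}(B)^\lambda\Big(\sum_{J\in\cP_b}\n{f_J}_{L^p_\#(B)}^2\Big)^{\frac{1-\lambda}2}.
\]
Sum $p$th powers over $B$, using H\"older's and Minkowski's inequalities, and apply \eqref{equ:rescale}. This yields
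\begin{equation}\label{equ:step}
\n{G_b}_p\lesssim\n{G_{2b}}_p^\lambda\,\big(D_Q(m-b)\,\cR\big)^{1-\lambda}.
\end{equation}

Fix an integer $h$, to be chosen below, and put $b=\lfloor2^{-h}m\rfloor$. We may assume $b\ge2j$, since otherwise $m$ is bounded. Apply \eqref{equ:step} at the levels $b,2b,\dots,2^{h-1}b$. At the last level, $\n{G_{2^hb}}_p\lesssim_h\cR$ by \eqref{equ:trivial}, because $m-2^hb<2^h$. Also
\[
D_Q(m-2^ib)\lesssim_{h,\ve}\ell^{(\eta+\ve)(1-2^{i-h})m}\qquad(0\le i<h).
\]
Together with Lemma~\ref{lem:start} and \eqref{equ:lambda}, this gives $\n{G_{2j}}_p\lesssim_{h,\ve}\ell^{\beta m}\cR$, where
\begin{align*}
\beta&=2^{-h}\big(d\alpha(1-\lambda)+\ve\big)+(\eta+\ve)(1-\lambda)\sum_{i=0}^{h-1}\lambda^i(1-2^{i-h})\\
&\le\eta+2\ve-2^{-h}(1-\lambda)\Big(\eta\sum_{i=0}^{h-1}(2\lambda)^i-d\alpha\Big).
\end{align*}
If $2\lambda\ge1$, the last bracket tends to $+\infty$ as $h\to\infty$. If $2\lambda<1$, it tends to $\eta/(1-2\lambda)-d\alpha$, which is positive by \eqref{equ:lambda} and the hypothesis $\eta>d\alpha-2/p$. Choose $h$ so that the bracket is positive, and then choose $\ve$ small. Neither choice depends on $j$, and $\eta':=\beta<\eta$.
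\end{proof}

\end{document}
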